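# Global multidimensional shock waves with vorticity for the 2-D and 3-D isothermal Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Multidimensional shock fronts of the compressible Euler equations are known to exist for a short time. Global stability of such fronts has been proved mainly for potential flow or under a symmetry assumption. We study the isothermal Euler equations in the whole space $\mathbb R^n$, $n=2,3$. A gas with density $|x|^{-k}$ and a large radial velocity develops a self-similar spherical shock of constant strength. We prove that this shock is globally stable under small perturbations of finite regularity, with no symmetry and with arbitrary vorticity. If the perturbation decays at spatial infinity, the solution tends to the self-similar one as $t\to\infty$. The proof rests on the fact that, for large speeds, the linearized Rankine–Hugoniot conditions reduce to the square of a dissipative first order boundary operator.

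**Keywords:** Euler equations, multidimensional shock, vorticity, global existence, multiplier, Hardy-type inequality

**Contents**

§1. Introduction
§2. The self-similar background solution
§3. Reformulation of the problem and some preliminaries
§4. Weighted energy estimates
§5. Proofs of Theorems 1.1 and 1.2
Appendix A. Computations on the shock surface
References

## §1. Introduction

Majda [13, 14] proved that a uniformly stable shock front of the multidimensional Euler equations persists for a short time; see also [2, 15]. Whether such a front can be stable for all time is much less understood.

For potential flow, global results were obtained by Godin in high dimensions or in special domains [6, 7], and by Li, Witt and Yin for a fast expanding piston [11] and for hypersonic flow past a cone [12]. Ginsberg and Rodnianski [5] treated decaying shocks in an irrotational model. All these models suppress the vorticity that a curved shock creates. For the Euler equations themselves, the recent results on piston-driven shocks [18] and on Guderley's imploding shock [4] assume radial symmetry.

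In this paper we give globally stable shocks for the Cauchy problem, with neither irrotationality nor symmetry. We consider the isothermal Euler equations with sound speed one,
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\rho=0,\qquad x\in\mathbb R^n,\ n=2,3. \tag{1.1}$$
Let a shock have unit normal $\nu$ and normal speed $\mathfrak s$. Denote the states ahead of it and behind it by $-$ and $+$. The Rankine–Hugoniot and entropy conditions are
$$\rho^+=m^2\rho^-,\qquad u^+=u^-+(m-m^{-1})\nu,\qquad m:=\mathfrak s-u^-\cdot\nu>1. \tag{1.2}$$

Put $\omega=x/|x|$. We perturb the initial state
$$\rho(0,x)=|x|^{-k},\qquad u(0,x)=a\,\omega. \tag{1.3}$$
Throughout, $\delta=n-k$ and $\eta$ are fixed numbers with
$$0<\delta<\frac{2n}{n+4},\qquad 0<\eta<\min\Big\{\frac\delta2,\ 1-\frac{(n+4)\delta}{2n}\Big\}. \tag{1.4}$$
Thus $4/3<k<2$ if $n=2$, and $15/7<k<3$ if $n=3$.

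For large $a$, problem (1.1), (1.3) has a self-similar solution $(\hat\rho^\pm,\hat u^\pm)$ with a single shock $|x|=bt$, where $b=a+O(1)$. It is constructed in §2, and both states extend smoothly across the shock. For another solution we write
$$V^\pm=\big(\ln(\rho^\pm/\hat\rho^\pm),\ u^\pm-\hat u^\pm\big).$$
For a function $V_0(x)$ we set
$$d(R)=\sum_{|\alpha|\le12}\ \sup_{|x|=R}R^{|\alpha|}|\partial^\alpha V_0(x)|.$$

**Theorem 1.1.** *There is $a_0=a_0(n,k,\eta)$ such that for each $a\ge a_0$ there are $\varepsilon_0,C>0$ with the following property. Let*
$$\rho(0,x)=|x|^{-k}e^{\sigma_0(x)},\qquad u(0,x)=a\omega+v_0(x),$$
*where $V_0=(\sigma_0,v_0)$ satisfies $\sup_{R>0} d(R)\le\varepsilon\le\varepsilon_0$. Then (1.1) has a global weak solution with these data and with a single $C^2$ shock*
$$|x|=t\big(b+\zeta(\ln t,\omega)\big),\qquad t>0.$$
*The solution is $C^1$ up to the shock on both sides and satisfies (1.2). For all $t>0$,*
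$$E(t):=\sum_\pm\sup_x\big(|V^\pm|+t|\nabla_{t,x}V^\pm|\big)+\sum_{|\alpha|\le2}\sup_\omega|\partial^\alpha\zeta(\ln t,\omega)|\le C\varepsilon. \tag{1.5}$$
*If in addition $d(R)\le\varepsilon R^{-\eta'}$ for $R\ge1$ and some $\eta'>\eta$, then*
$$E(t)\le C(\eta')\,\varepsilon\,t^{-\eta}\qquad(t\ge1). \tag{1.6}$$
*The shock and the flow behind it are unique in the class described in Proposition 5.1.*

One may also perturb the front and both states at a positive time, as in [14]. Data given at $t=1$ formally determine the time derivatives of the solution, through (1.1) and the density relation in (1.2). We call them *compatible* if (1.2) and its first $n$ time derivatives then hold at $t=1$.

**Theorem 1.2.** *Let $a\ge a_0$. At $t=1$ prescribe a front $|x|=b+\zeta_0(\omega)$ and perturbations $V_0^\pm$ on its two sides. Assume that these data are compatible and that*
$$\|\zeta_0\|_{C^{12}}+\|V_0^+\|_{C^{12}}+\sup_Rd(R)\le\varepsilon\le\varepsilon_0,$$
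*where $d$ is formed with $V_0^-$. Then (1.1)–(1.2) has a solution with a single shock for all $t\ge1$, and (1.5) holds. If $d(R)\le\varepsilon R^{-\eta'}$ for some $\eta'>\eta$, then (1.6) holds.*

**Remark 1.1.** The shock does not weaken. The density ratio of the background solution is constant in time, and it tends to $1/\delta$ as $a\to\infty$. To our knowledge, no earlier result gives the global asymptotic stability of such a shock for the multidimensional Euler equations under general rotational perturbations.

**Remark 1.2.** Estimate (1.5) requires no decay of $V_0$ at the origin or at infinity. If $V_0$ is homogeneous of degree zero, uniqueness shows that the solution is self-similar. This gives self-similar shock solutions with vorticity and without symmetry.

**Remark 1.3.** Expansion is the mechanism behind the global smooth solutions of Serre [16] and Grassin [8]. For the adiabatic exponent $1+2/n$, the projective symmetry used in [16] turns local solutions, including shock solutions, into global ones. In those flows sound travels only a finite distance in comoving coordinates. Here sound waves cross the shocked region, and are reflected by the shock, infinitely many times.

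**Remark 1.4.** For $a=0$, (1.3) generates the "champagne flow" of astrophysics [17]. Our proof needs $a$ large and does not cover that case. It also uses the isothermal pressure law.

We now describe the proof. The guiding idea comes from [11]. At large speed, a weighted multiplier estimate and a Hardy-type inequality on the shock show that the shock absorbs the waves behind it. For the Euler equations this cannot be applied directly. The shock injects vorticity, so the energy flux through it has no sign. Moreover, the vorticity stays in the fluid forever.

To handle the first difficulty we pass, as in Blokhin's method [3], to a wave equation for the logarithm $\sigma$ of the relative density, with a second order boundary condition. In the limit $b\to\infty$ this condition is exactly
$$Y^2\sigma=0,$$
including all lower order terms. Here $Y$ is a dissipative first order operator of the kind that occurs for potential flow. Products of such operators are familiar as absorbing boundary conditions [9]. We apply a multiplier and a Hardy-type inequality twice, first to $Y\sigma$ and then to $\sigma$. This controls the front, and hence the injected vorticity.

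For the second difficulty, note that in self-similar variables all particles behind the shock approach the origin. There the velocity is close to $(k/n)x/t$. This isotropic expansion damps the vorticity, while the approach to the origin amplifies its derivatives. Under (1.4) the damping wins for $n$ derivatives of the vorticity, which is enough to solve the nonlinear problem.

In §2 we construct the background solution. In §3 we fix the free boundary and treat the flow ahead of the shock. The main linear estimate is proved in §4, and the theorems in §5. Appendix A contains the linearization of (1.2) and the verification of the Lopatinski condition.

We use the following conventions.

- $s=n+1$ and $M=\sqrt\delta\in(0,1)$.
- In §§2–5, $C$ and $O(\cdot)$ depend only on $n,k,\eta$. They are independent of $b$.
- $C_b$ may depend also on $b$. No constant depends on the final time.

## §2. The self-similar background solution

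Let $\tau=\ln t$, $\xi=x/t$ and $r=|\xi|$. We look for
$$\hat\rho=t^{-k}e^{S(r)},\qquad \hat u=U(r)\omega,\qquad U=r-g(r).$$
Then (1.1) becomes
$$S'=gU',\qquad (1-g^2)U'=1-\delta+\frac{(n-1)g}{r}, \tag{2.1}$$
and the second equation is equivalent to
$$(1-g^2)g'=\delta-g^2-\frac{(n-1)g}{r}. \tag{2.2}$$
At a shock $r=b$, conditions (1.2) read
$$g_-(b)=m,\qquad g_+(b)=1/m,\qquad S_+(b)-S_-(b)=2\ln m. \tag{2.3}$$

**Lemma 2.1.** *Equation (2.2) has a solution $g$ on $[0,\infty)$ such that $g(r)\omega$ is smooth in $\xi$ and*

(i) *$g=\delta r/n+O(r^3)$ near $r=0$;*

(ii) *$0<g<M$ and $0<g'\le\delta$ for $r>0$;*

(iii) *$M-g=O(r^{-1})$ and $g^{(j)}=O(r^{-2})$ for $r\ge1$ and each $j\ge1$.*

**Proof.** Put $g=rf(z)$ with $z=r^2$. Then $2zf'=\delta-nf+zh(z,f)$ with $h$ analytic. Since $-n/2$ is not a positive integer, this Briot–Bouquet equation has an analytic solution with $f(0)=\delta/n$. This gives (i).

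Differentiating (2.2), we find
$$(1-g^2)g''=-\Big(2g(1-g')+\frac{n-1}r\Big)g'+\frac{(n-1)g}{r^2}. \tag{2.4}$$
At a first zero of $g'$ we would have $g''>0$, which is impossible. So $g'>0$. Then (2.2) gives $g<M$ and $g'\le(\delta-g^2)/(1-g^2)\le\delta$. Hence $g$ is global, and its limit is $M$ by (2.2).

For $r\ge1$ we have $2g(1-g')\ge1/C$, so (2.4) gives $g'=O(r^{-2})$. Integrating this bound, and differentiating (2.4) repeatedly, we obtain (iii). ∎

We take $g_+=g$, and omit the index $+$ from now on. Put $w=\hat u-\xi=-g\omega$ and $\varrho=e^{S(r)-S(b)}$. By Lemma 2.1 and (2.1),
$$-\delta I\le\nabla w\le0,\qquad \operatorname{div}(\varrho w)=-\delta\varrho,\qquad e^{M(r-b)}\le\varrho\le1\quad(r\le b). \tag{2.5}$$
For $r\ge1$ we also have
$$w=-M\omega+O(r^{-1}),\qquad \nabla S=M\omega+O(r^{-1}), \tag{2.6}$$
and all derivatives of $w$ and $\nabla S$ are $O(r^{-1})$.

**Lemma 2.2.** *For every large $a$ there are $b=a+O(1)$, a number $b'<b$, and a solution $(S_-,U_-)$ of (2.1) on $[b',\infty)$ with the following properties. It satisfies (2.3), $g_->1$, $U_->0$ and $U_-'<0$. The corresponding flow is smooth up to $t=0$ for $x\ne0$, and it has the data (1.3).*

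**Proof.** For large $b$, solve (2.1) with $g_-(b)=m:=1/g(b)$. Then $1/M<m\le C$. By (2.1), $U_-'<0$, so $g_-'>1$. As long as $U_-\ge0$ we have $g_-\le r$, and therefore
$$0<-U_-'\le\frac{k}{(m+r-b)^2-1}.$$
The integral of the right side over $[b,\infty)$ is at most $C$. So the solution is global, and $U_-$ stays positive and decreases to a limit $a(b)=b+O(1)$. The solution also extends slightly to the left of $b$.

In the variable $z=1/r$,
$$\frac{dU_-}{dz}=\frac{1-\delta+(n-1)(1-zU_-)}{(1-zU_-)^2-z^2},\qquad \frac{d}{dz}(S_-+k\ln r)=\frac1z\Big((1-zU_-)\frac{dU_-}{dz}-k\Big).$$
Both equations are regular at $z=0$, where $dU_-/dz=k$. Hence $U_-$ and $S_-+k\ln r$ are smooth in $z=t/|x|$. Also $a(b)$ is continuous, so it takes every large value. We fix the constant in $S_-$ by (1.3), and the constant in $S$ by (2.3). ∎

## §3. Reformulation of the problem and some preliminaries

### §3.1. The flow ahead of the shock

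**Lemma 3.1.** *Let $t_0\in\{0,1\}$. Let $V_0$ be given on $\{|x|\ge b't_0,\ x\neq0\}$, with $\sup d$ sufficiently small. Then (1.1) has a solution on $\{t\ge t_0,\ |x|\ge b't,\ x\ne0\}$ with $V^-=V_0$ at $t=t_0$, and*
$$\sum_{|\alpha|\le10}|x|^{|\alpha|}|\partial_{t,x}^\alpha V^-|\le C_b\sup\{d(R):\ |x|/C_b\le R\le C_b|x|\}. \tag{3.1}$$

**Proof.** The equations and the background are invariant under $(\rho,u)\mapsto(R^k\rho,u)(Rt,Rx)$. So it suffices to construct the solution for $1\le|x|\le2$, uniformly in the rescaled initial time $t_1=t_0/R$.

Choose $a_1$ with $U_-(b')+1<a_1<b'$, and let $a_2>U_-(b')+1$. For small $r_1>0$ and large $r_2$, all the points in question lie in
$$K=\{t_1\le t\le2/b',\ \ |x|\ge b't,\ \ r_1+a_1t\le|x|\le r_2-a_2t\}.$$
The background is smooth on the compact set $K$. All its characteristics leave $K$ through the lateral boundary, so $K$ is a domain of determinacy.

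In the variables $(\ln\rho,u)$, system (1.1) is symmetric hyperbolic. The standard perturbation theory [10], with finite propagation speed, gives a solution on $K$ for data that are $H^{12}$-close to the background. It also bounds $V^-$ in $H^{12}$ on each time slice by $C_b$ times the norm of its data. Sobolev's inequality and the equation give (3.1). The solutions on different dyadic pieces agree by local uniqueness. ∎

### §3.2. The problem behind the shock

Write $V=V^+=(\sigma,v)$. In the variables $(\tau,\xi)$, system (1.1) is equivalent to
$$\begin{cases}\big(\partial_\tau+(w+v)\cdot\nabla\big)\sigma+\operatorname{div}v+\nabla S\cdot v=0,\\ \big(\partial_\tau+(w+v)\cdot\nabla\big)v+v+(\nabla w)v+\nabla\sigma=0.\end{cases} \tag{3.2}$$
Here the background is subtracted at the same point $\xi$. As with Alinhac's good unknown [1], this keeps $\zeta$ out of the linearized interior equations.

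Let $B=\{|y|<b\}$. Fix a smooth cutoff $\chi_0$ that equals $1$ near $0$ and vanishes on $(-\infty,-1]$. We map $B$ onto the shocked region by
$$\xi=y+\chi_0(|y|-b)\,\zeta(\tau,\omega)\,\omega. \tag{3.3}$$
From now on $r=|y|$.

Given a small pair $\tilde X=(\tilde V,\tilde\zeta)$, we define a linear operator $L[\tilde X]$ as follows. In (3.2) replace $w+v$ by $w+\tilde v$, and pull back by (3.3) with $\zeta=\tilde\zeta$. Then
$$L[\tilde X]=L+\mathcal A,\qquad \mathcal A=\sum_jA^j\partial_{y_j}+A^0. \tag{3.4}$$
Here $L=L[0]$ is the linearization of (3.2). The matrices $A^1,\dots,A^n$ are symmetric. All the $A^j$ are smooth functions of $(y,\tilde v,\tilde\zeta,\partial\tilde\zeta)$ that vanish when $\tilde X=0$.

On $\Gamma=\mathbb R\times\partial B$, conditions (1.2) express $V$ through $\zeta$, $\partial\zeta$ and $V^-$:
$$V=\mathcal B\zeta+\mathcal N(\zeta)+\mathcal G(\zeta). \tag{3.5}$$
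The term $\mathcal N$ is a smooth function of $(\omega,\zeta,\partial\zeta)$ that vanishes to second order in $(\zeta,\partial\zeta)$. The term $\mathcal G$ is a smooth function of the same variables and of $V^-(\tau,(b+\zeta)\omega)$. It vanishes when $V^-=0$.

Write $v=v_r\omega+v'$ with $v'\perp\omega$. Let $\nabla'$, $\operatorname{div}'$, $\Delta'$ be the operators of the sphere of radius $b$. Put
$$\Lambda=\partial_\tau+\delta,\qquad M_b=g(b),\qquad h=(n-1)/b.$$
By Appendix A, the components $(\sigma,v_r,v')$ of $\mathcal B\zeta$ are
$$\mathcal B\zeta=\Big((2M_b\Lambda-h)\zeta,\ \ \big((1+M_b^2)\Lambda-M_bh\big)\zeta,\ \ -\frac{1-M_b^2}{M_b}\nabla'\zeta\Big). \tag{3.6}$$

We shall study the linear problem
$$L[\tilde X]V=F\ \text{ in }\mathbb R\times B,\qquad V=\mathcal B\zeta+G\ \text{ on }\Gamma. \tag{3.7}$$

**Lemma 3.2.** *Let $\tilde X,F,G$ be $C^\infty$, with $\tilde v,\tilde\zeta,\partial\tilde\zeta$ uniformly small. If $F$ and $G$ vanish for $\tau\le\tau_0$, then (3.7) has a $C^\infty$ solution $(V,\zeta)$ for all $\tau$, which vanishes for $\tau\le\tau_0$.*

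**Proof.** We use the linear theory of shock fronts ([13]; see also [15] and [2, Chapter 12]). It gives this conclusion for a symmetric hyperbolic operator with smooth coefficients and characteristics of constant multiplicity, provided that the boundary is noncharacteristic and the uniform Lopatinski condition for $(V,\zeta)$ holds.

Our operator has the characteristics of the Euler equations, so the multiplicities are constant. The two boundary hypotheses are stable under small changes of the coefficients. For $\tilde X=0$ they are checked in Appendix A. ∎

### §3.3. Norms

Fix $T\in\mathbb R$. Let $Z$ denote any of the fields $\partial_\tau$ and $b^{-1}(y_i\partial_j-y_j\partial_i)$. They act on $v$ by Lie differentiation, so they commute with $L$. Define
$$\|V\|_l^2=\sum_{|\alpha|\le l}\int_{-\infty}^T\!\int_Be^{2\eta(\tau-T)}\varrho\,|\partial_{\tau,y}^\alpha V|^2,\qquad |G|_l^2=\sum_{|\alpha|\le l}\int_{-\infty}^T\!\int_{\partial B}e^{2\eta(\tau-T)}|Z^\alpha G|^2.$$
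Let $\langle V\rangle_l=\sum_{|\alpha|\le l}|\partial^\alpha_{\tau,y}V|_0$. This norm includes normal derivatives. Let $\|V\|_{l,\Sigma}$ be the norm $\|V\|_l$ restricted to the shell
$$\Sigma=\{b-\sqrt b<r<b\}.$$
By (2.5), $\langle F\rangle_{l-1}\le C\|F\|_l$.

For $X=(V,\zeta)$ set
$$N_{l,T}(X)=\|V\|_l+|\zeta|_{l+1},\qquad N_l(X)=\sup_TN_{l,T}(X).$$
For fixed $b$, the norm $N_l$ is equivalent to the supremum of the $H^l\times H^{l+1}$ norms over time slabs of length one. In particular $N_s$ controls the $C^1\times C^2$ norm.

On a slab of dimension $n+1$ or $n$ we have $H^p\cdot H^q\subset L^2$ whenever $p,q\ge0$ and $p+q\ge s-1$. We apply this on each slab and sum. If $e$ has norm at most $\varepsilon$ in $H^s$ on every slab, and $1\le l\le s$, we obtain
$$\|(\partial e)V\|_{l-1}\le C_b\varepsilon\|V\|_{l-1},\qquad \|eV\|_l\le C_b\varepsilon\|V\|_l,\qquad \langle e\,\partial V\rangle_{l-1}\le C_b\varepsilon\langle V\rangle_l, \tag{3.8}$$
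and
$$\|[\partial^\alpha,e]\partial V\|_0\le C_b\varepsilon\|V\|_{l}\qquad(|\alpha|\le l). \tag{3.9}$$

## §4. Weighted energy estimates

**Theorem 4.1.** *Let $b$ be large, and let $N_{s,T'}(\tilde X)\le\varepsilon$ for all $T'\le T$, where $\varepsilon$ is small depending on $b$. Let $2\le l\le s$. Suppose that $(V,\zeta)$ is locally in $H^{l+1}$, vanishes for large negative $\tau$, and solves (3.7) for $\tau\le T$. Then*
$$\|V\|_l+\langle V\rangle_l+|\zeta|_{l+1}\le C_b\big(\|F\|_l+|G|_l\big). \tag{4.1}$$

We keep these hypotheses throughout the section. We may assume that $\varepsilon$ is so small that each factor $C_b\varepsilon$ below is as small as we wish.

### §4.1. Estimate of the tangential derivatives

**Lemma 4.2.** *We have*
$$\sum_{|\alpha|\le l}\|Z^\alpha V\|_0+\|V\|_{l,\Sigma}\le C\big(\|F\|_l+\langle V\rangle_l\big)+C_b\varepsilon\|V\|_l. \tag{4.2}$$

**Proof.** By (2.5),
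$$\varrho\,LV\cdot V=\tfrac12\partial_\tau(\varrho|V|^2)+\operatorname{div}\big(\tfrac12\varrho w|V|^2+\varrho\sigma v\big)+\tfrac\delta2\varrho|V|^2+\varrho\,v\cdot(I+\nabla w)v.$$
The last term is nonnegative. Multiply by $e^{2\eta(\tau-T)}$ and integrate. The term at $\tau=T$ is nonnegative, and $\eta<\delta/2$.

The matrices $A^j$ are symmetric and small in $C^1$. So the integral containing $\mathcal AV\cdot V$ is at most $C_b\varepsilon(\|V\|_0^2+|V|_0^2)$ in absolute value. Hence
$$\|V\|_0\le C\big(\|(L+\mathcal A)V\|_0+|V|_0\big).$$
Apply this to $Z^\alpha V$, and estimate $[\mathcal A,Z^\alpha]V$ by (3.8)–(3.9). This bounds the sum in (4.2).

The coefficient of $\partial_r$ in $L$ has the eigenvalues $-g$ and $-g\pm1$. On $\Sigma$ they stay away from zero, uniformly in $b$. We solve $LV=F-\mathcal AV$ for $\partial_rV$ and use induction on the number of radial derivatives. This bounds $\|V\|_{l,\Sigma}$. ∎

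### §4.2. A scalar estimate

We regard $\Sigma$ as the product of an interval and the sphere of radius $b$. On it we introduce
$$N=(1-M^2)\partial_r+M(\partial_\tau+1),\qquad H=(\partial_\tau+1)\Lambda-(1-M^2)\Delta',$$
$$P=H-N^2,\qquad Y=N+M\Lambda.$$
These operators commute with each other and with the fields $Z$. Recall that $\Lambda=\partial_\tau+M^2$.

We shall use the Hardy-type inequality that follows from
$$\int_{-\infty}^T(\varphi_\tau+q\varphi)^2d\tau=\int_{-\infty}^T(\varphi_\tau^2+q^2\varphi^2)d\tau+q\varphi(T)^2,\qquad q:=\delta-\eta>0. \tag{4.3}$$
It holds for every $\varphi$ vanishing in the far past.

**Lemma 4.3.** *Let $\mathcal E$ be a second order operator in $\partial_r$ and the fields $Z$. Assume that its coefficients are small in the Lipschitz norm, the smallness being independent of $b$. Let $z\in H^2$ vanish for large negative $\tau$ and near $r=b-\sqrt b$. Then*
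$$\langle z\rangle_1\le C\big(\|(P+\mathcal E)z\|_{0,\Sigma}+|Yz|_0\big). \tag{4.4}$$

**Proof.** Put
$$\beta=\frac{M(1-\eta)}{1-M^2},\qquad \varphi=e^{\beta(r-b)+\eta(\tau-T)}z,\qquad f=(\partial_\tau+q)\varphi.$$
Under this conjugation $N$ becomes $N_0=(1-M^2)\partial_r+M\partial_\tau$. The operators $P$ and $Y$ become
$$P_0\varphi=(\partial_\tau+1-\eta)f-N_0^2\varphi-(1-M^2)\Delta'\varphi,\qquad Y_0\varphi=N_0\varphi+Mf.$$

All integrals below are over $\tau\le T$, with the product measure. Integration by parts gives
$$\begin{aligned}\iint fP_0\varphi={}&\frac12\int_{\tau=T}\big(f^2-2MfN_0\varphi+(N_0\varphi)^2+(1-M^2)|\nabla'\varphi|^2\big)\\&+\iint\big((1-\eta)f^2+q(N_0\varphi)^2+q(1-M^2)|\nabla'\varphi|^2\big)\\&+(1-M^2)\int_\Gamma\big(Mf^2-fY_0\varphi\big).\end{aligned} \tag{4.5}$$
Let $\mathcal Q$ be the sum of the integrals of $\varphi^2+|\partial\varphi|^2$ over the interior, over $\{\tau=T\}$ and over $\Gamma$. Let $\mathcal Q'$ be the same sum without the term $\int_\Gamma|\nabla'\varphi|^2$.

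We use $M<1$, identity (4.3) in the interior and on $\Gamma$, and the relation $N_0\varphi=Y_0\varphi-Mf$. Then (4.5) gives
$$\mathcal Q'\le C\iint fP_0\varphi+C\int_\Gamma(Y_0\varphi)^2.$$
The multiplier $\partial_r\varphi$ gives the missing term:
$$\iint\partial_r\varphi\,P_0\varphi\ge\frac{1-M^2}2\int_\Gamma|\nabla'\varphi|^2-C\mathcal Q'.$$
So for a small constant $c>0$, independent of $b$,
$$\mathcal Q\le C\iint(f+c\,\partial_r\varphi)P_0\varphi+C\int_\Gamma(Y_0\varphi)^2.$$

Let $\mathcal E_0$ be the conjugate of $\mathcal E$. It is a real scalar operator, and the multiplier is a real first order expression. Integrating by parts, we bound $|\iint(f+c\,\partial_r\varphi)\mathcal E_0\varphi|$ by $C\mathcal Q$ times the Lipschitz norm of the coefficients. We may therefore replace $P_0$ by $P_0+\mathcal E_0$.

Finally $2\beta\ge M$, so $e^{2\beta(r-b)}\le\varrho$ by (2.5). The Cauchy–Schwarz inequality gives (4.4). ∎

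### §4.3. Estimate on the shock surface

**Lemma 4.4.** *Put*
$$\mathcal R=\|F\|_l+|G|_l+b^{-1/2}\big(\|V\|_{l,\Sigma}+\langle V\rangle_l+|\zeta|_{l+1}\big)+C_b\varepsilon\big(\|V\|_l+\langle V\rangle_l\big).$$
*Then*
$$\langle V\rangle_l+|\zeta|_{l+1}\le C\mathcal R. \tag{4.6}$$

**Proof.** There are four steps.

**Step 1. The limiting system.** Let $D=\partial_\tau-M\partial_r$. On $\Sigma$ we write (3.7) as
$$\begin{cases}D\sigma+(\partial_r+M)v_r+\operatorname{div}'v'=\hat F_0,\\(D+1)v_r+\partial_r\sigma=\hat F_1,\\(D+1)v'+\nabla'\sigma=\hat F',\end{cases} \tag{4.7}$$
with the boundary conditions
$$\sigma=2M\Lambda\zeta+\hat G_0,\qquad v_r=(1+M^2)\Lambda\zeta+\hat G_1,\qquad v'=-\frac{1-M^2}M\nabla'\zeta+\hat G'. \tag{4.8}$$
On $\Sigma$ we have $b/r=1+O(b^{-1/2})$. By (2.6), the operator in (4.7) differs from $L$ by coefficients that are $O(b^{-1/2})$ together with their derivatives. Also $M_b=M+O(b^{-1})$. Using (3.6) and (3.8), we get
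$$\langle\hat F\rangle_{l-1}+|\hat G|_l\le C\mathcal R. \tag{4.9}$$

**Step 2. The boundary condition is a square.** Apply $D+1$ to the first equation of (4.7). Subtract $\partial_r+M$ of the second and $\operatorname{div}'$ of the third. Since
$$(1-M^2)\big((D+1)D-(\partial_r+M)\partial_r-\Delta'\big)=H-N^2,$$
we obtain
$$N^2\sigma=H\sigma+e_1,\qquad |e_1|_{l-2}\le C\mathcal R. \tag{4.10}$$

Next add $M$ times the first equation of (4.7) to the second. The terms $\partial_rv_r$ cancel, and
$$N\sigma=M\sigma-(\Lambda+1)v_r-M\operatorname{div}'v'+\hat F_1+M\hat F_0.$$
Inserting (4.8), we find on $\Gamma$
$$N\sigma=-(H+M^2\Lambda^2)\zeta+e_2,\qquad |e_2|_{l-1}\le C\mathcal R. \tag{4.11}$$
The operators $H$ and $\Lambda$ are tangential. Therefore
$$\begin{aligned}Y^2\sigma&=N^2\sigma+2M\Lambda N\sigma+M^2\Lambda^2\sigma\\&=(H+M^2\Lambda^2)(\sigma-2M\Lambda\zeta)+e_1+2M\Lambda e_2.\end{aligned}$$
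Since $\sigma-2M\Lambda\zeta=\hat G_0$, this proves
$$|Y^2\sigma|_{l-2}\le C\mathcal R. \tag{4.12}$$

**Step 3. The wave equation.** In the interior, the errors in (4.7) would cost one derivative, so we return to the exact equations. In this step, derivatives are taken with respect to $(\tau,\xi)$, where $\xi$ is given by (3.3) with $\zeta=\tilde\zeta$. Let $\tilde D=\partial_\tau+(w+\tilde v)\cdot\nabla$, and write $F=(F_0,F_v)$.

Apply $\tilde D+1$ to the first equation of (3.7), and subtract $\operatorname{div}+\nabla S\cdot{}$ of the second. The second derivatives of $v$ cancel:
$$\begin{aligned}(\tilde D+1)\tilde D\sigma-\Delta\sigma-\nabla S\cdot\nabla\sigma={}&(\tilde D+1)F_0-(\operatorname{div}+\nabla S\cdot)F_v\\&+\sum_{i,j}\partial_i(w+\tilde v)_j\,\partial_jv_i-(\tilde D\nabla S)\cdot v\\&+(\operatorname{div}+\nabla S\cdot)\big((\nabla w)v\big).\end{aligned}$$
By (2.6), every term containing $v$ has a small coefficient. Return to the variables $(\tau,y)$, multiply by $1-M^2$, and move the small first order terms to the right side. By (3.8) we get
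$$(P+\mathcal E)\sigma=e_3,\qquad \|e_3\|_{l-1,\Sigma}\le C\mathcal R. \tag{4.13}$$
Each coefficient of the second order operator $\mathcal E$ is a sum of two terms. One is $O(b^{-1/2})$ together with its derivatives. The other has norm at most $C_b\varepsilon$ in $H^s$ on every slab. So Lemma 4.3 applies to $\mathcal E$.

Choose $\chi(r)$ equal to $1$ near $r=b$ and to $0$ near $r=b-\sqrt b$, with derivatives $O(b^{-1/2})$. Let $J$ be a product of at most $l-1$ factors $Z$ or $Y$. Then $J$ commutes with $P$. By (4.13) and (3.9),
$$\|(P+\mathcal E)(\chi J\sigma)\|_{0,\Sigma}\le C\mathcal R. \tag{4.14}$$

**Step 4. Two applications of Lemma 4.3.** First take $z=\chi Z^\alpha Y\sigma$ with $|\alpha|\le l-2$. By (4.12) and (4.14),
$$|Y\sigma|_{l-1}\le C\mathcal R.$$
Next take $z=\chi Z^\alpha\sigma$ with $|\alpha|\le l-1$. The last estimate and (4.14) give
$$|\sigma|_l+|\partial_r\sigma|_{l-1}\le C\mathcal R.$$

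Now (4.8) gives $|\Lambda\zeta|_l\le C\mathcal R$. Applying (4.3) to $e^{\eta(\tau-T)}Z^\alpha\zeta$, we get
$$|\zeta|_l+|\partial_\tau\zeta|_l\le C\mathcal R.$$
Then (4.11) gives $|\Delta'\zeta|_{l-1}\le C\mathcal R$. The elliptic estimate on the sphere is uniform for $b\ge1$, so $|\zeta|_{l+1}\le C\mathcal R$.

Finally, (4.8) bounds the tangential derivatives of $V$ on $\Gamma$. Solving (4.7) for $\partial_rV$ and using (4.9), we bound the normal derivatives. This proves (4.6). ∎

### §4.4. Estimate near the origin

At the origin $w$ vanishes, and the fields $Z$ do not control all derivatives. Here we use the vorticity equation.

**Lemma 4.5.** *Let $\mathcal T=\sum_{|\alpha|\le l}\|Z^\alpha V\|_0+\|F\|_l+\varepsilon\|V\|_l$. Then $\|V\|_l\le C_b\mathcal T$.*

**Proof.** Let $r_0>0$ be a small number, chosen below. On $r_0\le r\le b$ the coefficient of $\partial_r$ in $L$ is invertible. As in Lemma 4.2, the part of $\|V\|_l$ over this region is at most $C_b\mathcal T$.

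On $r\le2r_0$ we have $\xi=y$, and $\varrho$ is comparable to a constant. Let $\chi$ be a cutoff supported in this ball and equal to $1$ for $r\le r_0$. Terms containing $\nabla\chi$ have just been estimated.

Put $\Omega_{ij}=\partial_iv_j-\partial_jv_i$. Since $\nabla w$ is symmetric, the second equation of (3.7) gives
$$\tilde D\Omega_{ij}+\Omega_{ij}+\sum_p\big(\Omega_{pj}\partial_iw_p+\Omega_{ip}\partial_jw_p\big)=e_{ij},\qquad \|\chi e\|_{l-1}\le C_b\mathcal T.$$
Here $e$ consists of first derivatives of $F$ and of products $\nabla\tilde v\,\nabla v$.

By Lemma 2.1(i), $\nabla w=-(\delta/n)I+O(r^2)$. Let $\Omega^{j,\alpha}=\partial_\tau^j\partial_y^\alpha\Omega$ with $j+|\alpha|\le l-1$. Then
$$\tilde D\Omega^{j,\alpha}+\Big(1-\frac{(|\alpha|+2)\delta}n\Big)\Omega^{j,\alpha}=O(r^2)|\partial_\tau^j\nabla^{|\alpha|}\Omega|+\sum_{i<|\alpha|}O\big(|\partial_\tau^j\nabla^i\Omega|\big)+e^{j,\alpha},$$
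where $\|\chi e^{j,\alpha}\|_0\le C_b\mathcal T$ by (3.9).

Multiply by $\chi^2e^{2\eta(\tau-T)}\Omega^{j,\alpha}$ and integrate. We have $\operatorname{div}w=-\delta+O(r^2)$ and $|\alpha|\le n$. So the coefficient of $|\Omega^{j,\alpha}|^2$ is at least
$$1-\frac{(n+2)\delta}n+\frac\delta2-\eta-Cr_0^2-C_b\varepsilon=1-\frac{(n+4)\delta}{2n}-\eta-Cr_0^2-C_b\varepsilon.$$
By (1.4), this is positive for small $r_0$ and $\varepsilon$. Summing over all $\alpha$ of the same length and using induction on $|\alpha|$, we get
$$\|\chi\Omega\|_{l-1}\le C_b\mathcal T. \tag{4.15}$$

It remains to estimate $\operatorname{div}v$ and $\nabla\sigma$. The equations express them as
$$\operatorname{div}v=-\partial_\tau\sigma-w\cdot\nabla\sigma-\nabla S\cdot v+\dots,\qquad \nabla\sigma=-\partial_\tau v-w\cdot\nabla v-(I+\nabla w)v+\dots,$$
where the dots are components of $F-\mathcal AV$. For a compactly supported vector field, the $L^2$ norm of the gradient is bounded by those of the divergence and the curl. Also $|w|\le2r_0$ on the support of $\chi$. Hence, for small $r_0$ and $j+i\le l-1$, (4.15) gives
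$$\|\chi\partial_\tau^j\nabla^{i+1}V\|_0\le C_b\Big(\mathcal T+\|\chi\partial_\tau^{j+1}\nabla^iV\|_0+\sum_{i'\le i}\|\chi\partial_\tau^j\nabla^{i'}V\|_0\Big).$$
The pure time derivatives are contained in $\mathcal T$. Induction on $i$ completes the proof. ∎

**Proof of Theorem 4.1.** Insert (4.2) into (4.6). The constant $C$ in these estimates does not depend on $b$. So we may fix $b$ so large that the terms with the factor $b^{-1/2}$ are absorbed. Together with (4.2), this gives
$$\sum_{|\alpha|\le l}\|Z^\alpha V\|_0+\langle V\rangle_l+|\zeta|_{l+1}\le C\big(\|F\|_l+|G|_l\big)+C_b\varepsilon\big(\|V\|_l+\langle V\rangle_l\big).$$
Combine this with Lemma 4.5, and take $\varepsilon$ small depending on $b$. This proves (4.1). ∎

## §5. Proofs of Theorems 1.1 and 1.2

We choose $a_0$ so that Lemma 2.2 and Theorem 4.1 apply, and we fix $b$. We first solve the problem with source terms,
$$L[X]V=F,\qquad V|_\Gamma=\mathcal B\zeta+\mathcal N(\zeta)+\mathcal G(\zeta)+G,\qquad X=(V,\zeta). \tag{5.1}$$
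In $\mathcal G$, we allow $V^-$ to be any function given on $\mathbb R\times\{|r-b|\le b-b'\}$. Let $d_j$ be the sum of the norms of $V^-$ in $C^{s+1}$ and of $F,G$ in $H^s$, taken on the slab $j\le\tau\le j+1$.

**Proposition 5.1.** *There is $\varepsilon_1>0$ such that the following hold if $\sup_jd_j\le\varepsilon$ and $\varepsilon$ is small.*

(i) *Problem (5.1) has a solution for all $\tau\in\mathbb R$, with $N_s(X)\le C_b\varepsilon$.*

(ii) *If $d_j\le\varepsilon e^{-\eta'j}$ for $j\ge0$, where $\eta'>\eta$, then $N_{s,T}(X)\le C_b(\eta')\,\varepsilon e^{-\eta T}$ for $T\ge0$.*

(iii) *Two solutions on $\tau\le T_0$ that both satisfy $\sup_{T\le T_0}N_{s,T}\le\varepsilon_1$ coincide there.*

**Proof. Step 1. Smooth data that vanish in the far past.** Let $X_0=0$. Define $X_{i+1}$ by
$$L[X_i]V_{i+1}=F,\qquad V_{i+1}|_\Gamma=\mathcal B\zeta_{i+1}+\mathcal N(\zeta_i)+\mathcal G(\zeta_i)+G.$$
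As long as $N_s(X_i)$ is small, Lemma 3.2 gives a smooth $X_{i+1}$ vanishing in the far past. Put
$$D_T^2=\sum_{j\le T}e^{2\eta(j-T)}d_j^2\le C\varepsilon^2.$$
Theorem 4.1 with $l=s$ and the composition estimates on each slab give
$$N_{s,T}(X_{i+1})\le C_b\big(D_T+N_s(X_i)\,N_{s,T}(X_i)\big).$$
For small $\varepsilon$, induction yields
$$N_{s,T}(X_i)\le2C_bD_T\qquad\text{for all }i\text{ and }T. \tag{5.2}$$

The difference $X_{i+1}-X_i$ solves (3.7) with $\tilde X=X_i$. Its interior source is $(L[X_{i-1}]-L[X_i])V_i$. Its boundary source is $(\mathcal N+\mathcal G)(\zeta_i)-(\mathcal N+\mathcal G)(\zeta_{i-1})$. On the slabs of both dimensions $H^{s-1}$ is an algebra, and $s-1\ge2$. So Theorem 4.1 with $l=s-1$ gives
$$N_{s-1}(X_{i+1}-X_i)\le C_b\varepsilon\,N_{s-1}(X_i-X_{i-1}). \tag{5.3}$$
Hence the iterates converge to a solution, which satisfies (5.2).

**Step 2. General data.** Cut the data off in the far past and mollify them. The bounds on $d_j$ in (i) and (ii) are preserved up to a constant factor. The solutions from Step 1 satisfy (5.2) uniformly. By compactness, a subsequence converges locally in $C^1\times C^2$ to a solution of (5.1). The bounds pass to the limit, which proves (i). Under the hypothesis of (ii), $D_T\le C(\eta')\varepsilon e^{-\eta T}$, and (ii) follows.

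**Step 3. Uniqueness.** Let $X^*$ be the difference of two solutions. Multiply it by a cutoff in $\tau$ that equals $0$ for $\tau\le-K-1$ and $1$ for $\tau\ge-K$. Apply Theorem 4.1 with $l=s-1$, as for (5.3). The cutoff produces errors of size at most $C_be^{-\eta(K+T_0)}$. Letting $K\to\infty$, we obtain
$$N_{s-1,T_0}(X^*)\le C_b(\varepsilon+\varepsilon_1)N_{s-1,T_0}(X^*).$$
So $X^*=0$ if $\varepsilon$ and $\varepsilon_1$ are small. ∎

**Proof of Theorem 1.1.** Lemma 3.1 with $t_0=0$ gives the flow ahead of the shock. Apply Proposition 5.1 with this $V^-$ and with $F=G=0$. By (3.1), $d_j\le C_b\varepsilon$. Under the decay hypothesis, $d_j\le C_b(\eta')\varepsilon e^{-\eta'j}$ for $j\ge0$.

The map (3.3) is a diffeomorphism. Undoing it gives a solution of (1.1) behind the shock that satisfies the jump relations in (1.2). The inequality $m>1$ holds because it holds strictly for the background. Estimates (1.5) and (1.6) follow from Proposition 5.1, (3.1) and Sobolev's inequality.

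Finally, $u$ is bounded and $\rho\le C_b(|x|+t)^{-k}$ with $k<n$. By dominated convergence, the initial data are attained in $L^1_{\rm loc}$. ∎

**Proof of Theorem 1.2.** Extend $V_0^-$ to $|x|\ge b'$, and apply Lemma 3.1 with $t_0=1$. Extend $V^-$ to $\tau<0$ near $r=b$, with $C^{s+1}$ norm at most $C_b\varepsilon$.

The equations determine $\partial_\tau^jV$ and $\partial_\tau^j\zeta$ at $\tau=0$ recursively for $j\le s$. Indeed, the first component of (3.5) can be solved for $\partial_\tau\zeta$, since $M_b\neq0$. Each step costs one derivative, so all these functions have norm at most $C_b\varepsilon$ in $C^{s+1}$.

Let $X_a$ be the resulting Taylor polynomial in $\tau$, cut off for $\tau\le-1$. Let $F_a$ and $G_a$ be its residuals in the interior equation and in (3.5). By construction and compatibility, they vanish at $\tau=0$ together with their first $s-1$ time derivatives. Hence
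$$F=F_a\mathbf 1_{\tau<0},\qquad G=G_a\mathbf 1_{\tau<0}$$
have norm at most $C_b\varepsilon$ in $H^s$ on every slab.

Solve (5.1) with these sources. By Proposition 5.1(iii), the solution equals $X_a$ for $\tau\le0$, so it takes the prescribed data at $\tau=0$. For $\tau>0$ the sources vanish, and we conclude as in the preceding proof. ∎

## Appendix A. Computations on the shock surface

**Derivation of (3.6).** Let $V^-=0$, and work to first order in $\zeta$. The front $|x|=t(b+\zeta)$ has normal $\nu=\omega-\nabla'\zeta$ and normal speed $b+\zeta+\zeta_\tau$. So the variation of $m$ is
$$\dot m=(\partial_\tau+1-U_-')\zeta.$$
The background value of $m$ is $1/M_b$. Linearizing (1.2), we get
$$\sigma=(S_-'-S_+')\zeta+2M_b\dot m,\qquad v_r=(U_-'-U_+')\zeta+(1+M_b^2)\dot m,\qquad v'=-(M_b^{-1}-M_b)\nabla'\zeta.$$
By (2.1) and (2.3), at $r=b$ we have
$$U_+'=\frac{1-\delta+M_bh}{1-M_b^2},\qquad U_-'=-\frac{M_b^2(1-\delta)+M_bh}{1-M_b^2},\qquad S_+'=M_bU_+',\qquad S_-'=\frac{U_-'}{M_b}.$$
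Therefore
$$(M_b^{-1}-2M_b)U_-'-M_bU_+'=-2M_b(1-\delta)-h,$$
$$-M_b^2U_-'-U_+'=-(1+M_b^2)(1-\delta)-M_bh.$$
Substituting these identities gives (3.6).

**The uniform Lopatinski condition.** The uniform stability of isothermal shocks is classical [2, 13]. We check it in the form needed for Lemma 3.2.

Freeze the principal parts of $L$ and $\mathcal B$ at a boundary point. The normal speeds are $-M_b$, with multiplicity $n-1$, and $-M_b\pm1$. So the boundary is noncharacteristic and $n$ characteristics enter $B$. This matches $n+1$ boundary equations with one unknown $\zeta$.

Let $\lambda$ and $\mu$ be the time frequency and the tangential frequency, with $\operatorname{Re}\lambda>0$. Put
$$\kappa=\sqrt{\lambda^2+(1-M_b^2)|\mu|^2},\qquad \operatorname{Re}\kappa\ge\operatorname{Re}\lambda,$$
and $N_b=(1-M_b^2)\partial_r+M_b\lambda$. The computation leading to (4.10) gives $N_b^2\sigma=\kappa^2\sigma$. So solutions that decay into the domain satisfy $N_b\sigma=\kappa\sigma$. This relation extends by continuity to $\operatorname{Re}\lambda=0$.

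The computation leading to (4.11), with the boundary conditions, gives
$$\sigma=2M_b\lambda\zeta,\qquad N_b\sigma=-(\kappa^2+M_b^2\lambda^2)\zeta.$$
Hence $(\kappa+M_b\lambda)^2\zeta=0$.

If $\operatorname{Re}\lambda>0$, then $\operatorname{Re}(\kappa+M_b\lambda)>0$. If $\operatorname{Re}\lambda=0$, then $\kappa$ is either real and nonnegative, or imaginary with the sign of $\operatorname{Im}\lambda$. Thus $\kappa+M_b\lambda\ne0$ whenever $\operatorname{Re}\lambda\ge0$ and $(\lambda,\mu)\ne0$. So $\zeta=0$, and then $V=0$. This is the uniform Lopatinski condition.
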